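\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Poles of Painlev\'e I, II and IV Transcendents\\ and their Exact Lattice Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the lattice pattern of the poles of Painlev\'e transcendents, known since Boutroux as an asymptotic phenomenon, has an exact form. For every solution of Painlev\'e I, II or IV, and all values of the parameters, the poles are the images of the lattice points of finitely many explicit convex polygons. The interiors of the polygons are mapped diffeomorphically onto pairwise disjoint domains, and each straight row of lattice points is carried to a row of poles by a univalent function. The distortion of the lattice is therefore bounded by absolute constants. The proofs rest on a comparison inequality for the Thurston metrics of two anharmonic oscillators. As applications, we classify the roots of the generalised Okamoto polynomials by a rectangle and four triangles, and we confine the pole fields of Painlev\'e I to their Boutroux sectors under an explicit condition on the Stokes multipliers, which covers the case of Dubrovin's conjecture.
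\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification:} 34M55; 34M56; 30C55; 30F60; 57M50

\section{Introduction}

The subject of this paper is the position of the poles of arbitrary solutions of the three Painlev\'e equations whose solutions are meromorphic in the whole plane,
\begin{align*}
{\rm P}_{\rm I}\colon\quad &\om''=6\om^2-z,\\
{\rm P}_{\rm II}\colon\quad &\om''=2\om^3+z\om+\alpha,\\
{\rm P}_{\rm IV}\colon\quad &\om''=\frac{\om'^2}{2\om}+\frac32\om^3+4z\om^2+2\big(z^2+1-2\theta_\infty\big)\om-\frac{8\theta_0^2}{\om}.
\end{align*}
The parameters are arbitrary complex numbers. We choose the sign of $\theta_0$ so that $\Re\theta_0\geq0$.

Plots of the poles look alike whichever solution is chosen. One sees a few fields, in each of which the poles form a gently bent lattice \cite{clarkson,fw}. The pattern is already sharp for the first poles and for small parameters. The existing explanations, however, are asymptotic. They require either $z$ to be large \cite{boutroux,mas10}, or the degree of a rational solution to be large \cite{bb,bm2,bm4,mr18,mr21}.

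Exact results mostly concern special solutions. Masoero \cite{mas14} labelled the poles of the tritronqu\'ee solution of ${\rm P}_{\rm I}$ by coverings of the sphere, and Costin, Huang and Tanveer \cite{cht} proved Dubrovin's conjecture \cite{dgk} that these poles lie in a single sector. Masoero and Roffelsen \cite{mr18} labelled the roots of the generalised Hermite polynomials by coverings and left open the corresponding classification for the generalised Okamoto polynomials. The real roots of the latter were counted by Roffelsen and Stokes \cite{rs}.

We prove a lattice theorem which holds for all poles of all solutions and involves no large parameter. To state it we need the oscillator attached to a pole and some combinatorics.

\subsection{Poles and oscillators}

In the cases II and IV we reserve the word \emph{pole} for poles with residue $-1$. Those with residue $+1$ are covered by the symmetries $\om\mapsto-\om$, $\alpha\mapsto-\alpha$ and $\om(z)\mapsto-i\om(iz)$, $\theta_\infty\mapsto1-\theta_\infty$.

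A solution is determined by the position $a$ of one pole and one free coefficient of its Laurent series there, and both can be prescribed arbitrarily \cite{gls}. To these data the isomonodromy method attaches the oscillator $\psi''=V\psi$, where
\begin{equation}\label{eq:V}
\begin{aligned}
V_{\rm I}&=4\la^3-2a\la+h, &&&& N=5,\\
V_{\rm II}&=\big(\la^2+\tfrac12a\big)^2+2\nu\la+h, &&\nu=\alpha+\tfrac12, && N=6,\\
V_{\rm IV}&=(\la+a)^2+2\nu+h\la^{-1}+\big(\theta_0^2-\tfrac14\big)\la^{-2},\quad &&\nu=1-\theta_\infty,\quad && N=4.
\end{aligned}
\end{equation}
Here $h$ is a non-constant affine function of the free coefficient, and $N$ is the number of Stokes sectors. We write $\psi_k$ for the solution subdominant in the sector $|\arg\la-2\pi k/N|<\pi/N$. In case IV, $k$ runs over $\Z$, and we add the solution $\psi_o=\la^{\frac12+\theta_0}(1+O(\la))$. The family of lines $\C\psi_p$, up to linear isomorphism of the solution space, is the \emph{configuration} of the oscillator. It is the same for all poles of a given solution $\om$, see Proposition \ref{pro:char}. We denote by $W_{pq}$ the Wronskian of $\psi_p$ and $\psi_q$.

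\subsection{Triangulations and lattices}

Let $P$ be an $N$-gon with vertices $k\in\Z/N\Z$ in counterclockwise order. In case IV it has a further vertex, an interior puncture $o$, and we name arcs by their lifts to the universal cover, whose vertices are $o$ and $k\in\Z$. A triangulation $T$ of $P$ has $2$, $3$ or $4$ \emph{edges} in the cases I, II, IV. The \emph{sides} of $P$ are not counted as edges. In case IV a triangle may be glued to itself along the only edge at $o$, which is then called \emph{folded}. There are finitely many triangulations.

Each edge $e=pr$ is the diagonal of a quadrilateral $p,q,r,s$, listed counterclockwise. It carries the Fock--Goncharov cross-ratio \cite{fg}
\begin{equation}\label{eq:X}
X_e=\frac{W_{qr}W_{ps}}{W_{pq}W_{rs}}.
\end{equation}
For $t\in\C^T$, let $\sigma_p(t)$ be the sum of the $t_e$ over all ends of edges at the vertex $p$ of $P$. The constraints
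\begin{equation}\label{eq:constraints}
\sum_{k=1}^N(-1)^k\sigma_k(t)=2\nu\quad\text{(cases II, IV)},\qquad \sigma_o(t)=2\theta_0\quad\text{(case IV)}
\end{equation}
define a complex affine plane $E_T\subset\C^T$. We put
\[
\U_T=\{t\in E_T\colon \Re t_e\geq0\text{ for all }e\}.
\]
Let $\U_T^\circ$ be the open subset of $E_T$ on which $\Re t_e>0$ for every edge that is not folded. The \emph{weight} of $t\in\U_T$ is $\Re t$, extended by zero to all arcs of $P$.

\begin{Def}
Let $\om$ be a solution with at least one pole. A triangulation $T$ is \emph{admissible} for $\om$ if $\U_T\neq\varnothing$ and $W_e\neq0$ for all its edges. In that case we set
\[
\Pi_T=\big\{t\in\U_T\colon |e^{2\pi it_e}|=|X_e|\text{ for all }e\big\},\qquad
\Lambda_T=\big\{t\in E_T\colon e^{2\pi it_e}=X_e\text{ for all }e\big\},
\]
and $\Pi_T^\circ=\Pi_T\cap\U_T^\circ$.
\end{Def}

The set $\Pi_T$ is a convex polygon in a real plane, possibly unbounded or degenerate. The set $\Lambda_T$ is a translated lattice of rank two in the same plane, see Lemma \ref{lem:linear}.

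\subsection{Outline and main results}

In Section \ref{sec:poles} we characterise the poles of a solution by their configuration. In Section \ref{sec:dissections} we glue, for each $t\in\U_T$, an oscillator of the form \eqref{eq:V} out of hyperbolic triangles and flat strips. Its parameter $a$ defines a map
\[
A_T\colon\ \U_T\to\C,
\]
which depends on the equation but not on the solution. Section \ref{sec:comparison} contains the main step, an inequality between any two oscillators with the same value of $a$. From it we deduce the next two theorems.

\begin{thm}\label{thm:lattice}
Let $\om$ be any solution of ${\rm P}_{\rm I}$, ${\rm P}_{\rm II}$ or ${\rm P}_{\rm IV}$ with at least one pole, and let $T$ run over its admissible triangulations.
\begin{enumerate}
\item[\rm(i)] The poles of $\om$ are exactly the points $A_T(t)$ with $t\in\Lambda_T\cap\Pi_T$. Two labels $(T,t)$ give the same pole if and only if they have the same weight.
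\item[\rm(ii)] $A_T$ is a real-analytic diffeomorphism of $\Pi_T^\circ$ onto a domain $D_T\subset\C$. The domains $D_T$ are pairwise disjoint, and the poles in $D_T$ are exactly the images of the lattice points of $\Pi_T^\circ$.
\end{enumerate}
\end{thm}

We call the $D_T$ the \emph{pole fields} of $\om$. Only lattice points on the boundary of their polygon can share a weight.

\begin{thm}\label{thm:univalent}
The map $A_T$ is holomorphic on $\U_T^\circ$. Let $t\in\U_T$ and let $v\neq0$ be a real vector parallel to $E_T$. Then the function $s\mapsto A_T(t+sv)$ is holomorphic and univalent in the interior of the vertical strip or half-plane $\{s\in\C\colon t+sv\in\U_T\}$.
\end{thm}

Every row of poles in a field, in any rational direction, is thus the image of an arithmetic progression under a univalent function. This accounts for the regularity seen in the plots.

\begin{cor}\label{cor:distortion}
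Let $t\in\Lambda_T\cap\Pi_T^\circ$. The differential $L$ of $A_T$ at $t$ maps the integer vectors parallel to $E_T$ onto a lattice in $\C$. If $v$ is such a vector and $t\pm Rv\in\Pi_T$ for some $R>1$, then the poles with labels $t$ and $t+v$ satisfy
\[
\big|A_T(t+v)-A_T(t)-L(v)\big|\leq\frac{2R-1}{(R-1)^2}\,|L(v)|.
\]
The period ratios of the lattices at these two poles are at hyperbolic distance at most $\log\frac{R+1}{R-1}$.
\end{cor}

These bounds do not depend on the equation, its parameters or the solution.

Section \ref{sec:applications} gives two applications. The first concerns rational solutions and settles the classification problem of \cite[Section~5]{mr18}. The polynomials $H_{m,n}$ and $Q_{m,n}$ are normalised as in \cite{mr18}. Since $Q_{m,n}=Q_{1-m-n,m}$, the two ranges below contain every generalised Okamoto polynomial.

\begin{thm}\label{thm:rational}
Let $m,n\geq1$ or $m,n\leq0$. If the generalised Okamoto polynomial $Q_{m,n}$ is not constant, its roots lie in five disjoint pole fields. They are labelled by an $|m|\times|n|$ rectangle, two triangles with $\frac12m(m-1)$ lattice points each, and two triangles with $\frac12n(n-1)$ lattice points each.

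For $m,n\geq1$, the roots of the generalised Hermite polynomial $H_{m,n}$ fill one field, labelled by an $m\times n$ rectangle. The roots of the $n$-th Yablonskii--Vorob'ev polynomial fill one field, labelled by a triangle with $\frac12n(n+1)$ lattice points.
\end{thm}

The second application concerns ${\rm P}_{\rm I}$. Its Stokes multipliers $s_k$, $k\in\Z/5\Z$, satisfy $|s_k|=|W_{k-1,k+1}|$ in the normalisation of Section \ref{sec:poles}. Let $T_k$ consist of the two diagonals of the pentagon at the vertex $k$. It is admissible if and only if $s_{k-1}s_{k+1}\neq0$.

\begin{thm}\label{thm:sector}
Let $\om$ solve ${\rm P}_{\rm I}$. If $0<|s_{k+1}|^2\leq1+|s_{k-1}|$ and $0<|s_{k-1}|^2\leq1+|s_{k+1}|$, then the whole field $D_{T_k}$ lies in the sector $|\arg(-e^{-4\pi ik/5}z)|<\pi/5$.
\end{thm}

We close with three comments on earlier work.

\begin{rem}
All poles of the tritronqu\'ee solution lie in $D_{T_0}$, and it has $|s_{\pm1}|=1$. Theorem \ref{thm:sector} therefore contains Dubrovin's conjecture. The proof in \cite{cht} estimates the error of explicit approximate solutions. The one given here needs no numerical estimates.
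\end{rem}

\begin{rem}
The gluing construction is Thurston's grafting, see \cite{dumas}. That it produces all oscillators is a theorem of Gupta and Mj \cite{gm} and of Ghosh and Gupta \cite{gg}. Gupta and Mj also used it to list the polynomial potentials with given asymptotic values \cite[Section~5]{gm}. In the cases I and II, part (i) of Theorem \ref{thm:lattice} is in essence their result combined with isomonodromy. The new ingredient, on which part (ii) and Theorems \ref{thm:univalent} and \ref{thm:sector} depend, is Theorem \ref{thm:comparison}.
\end{rem}

\begin{rem}
The closest relatives of Theorem \ref{thm:univalent} belong to Teichm\"uller theory. McMullen \cite{mcmullen} proved that complex earthquakes are holomorphic, and that they are injective when the Teichm\"uller space has dimension one. For closed surfaces, conformal grafting is injective when the lamination is fixed, by Scannell and Wolf \cite{sw}, and when the hyperbolic metric is fixed, by Dumas and Wolf \cite{dw}. Theorem \ref{thm:comparison} lets both vary at once. Like \cite{sw} it uses the curvature equation, and like Tanigawa \cite{tanigawa} it uses the map which collapses the flat pieces.
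\end{rem}

\section{Poles of solutions and anharmonic oscillators}\label{sec:poles}

\subsection{Subdominant solutions}

Let $M=\C$ in the cases I, II and $M=\C^*$ in case IV, and let $\widetilde M$ be the universal cover. Put
\[
S_{\rm I}=\tfrac45\la^{5/2}-a\la^{1/2},\qquad S_{\rm II}=\tfrac13\la^3+\tfrac12a\la+\nu\log\la,\qquad S_{\rm IV}=\tfrac12\la^2+a\la+\nu\log\la .
\]
In each case $\sqrt V=S'+O(|\la|^{-3/2})$, and \emph{$S$ does not depend on $h$}. We normalise the subdominant solutions \cite{sibuya} by
\begin{equation}\label{eq:psik}
\psi_k=(2S')^{-1/2}e^{-(-1)^kS}\big(1+O(|\la|^{-1/2})\big)
\end{equation}
in closed subsectors of $|\arg\la-2\pi k/N|<3\pi/N$. By Cauchy's estimate the error term has derivative $O(|\la|^{-3/2})$.

Then $W_{k,k+1}=\pm1$. Continuation along $\la\mapsto e^{2\pi i}\la$ turns $\psi_{k+N}$ into a multiple of $\psi_k$, and $\psi_o$ into a multiple of itself. The factors do not depend on $(a,h)$, and in case I they have modulus one. Hence, for two oscillators of the same family, the quotient of their Wronskians $W_{pq}$ depends only on the arc $pq$ of $P$, and it equals $1$ on the sides. In the cases I and II we represent the vertices by $k=0,\dots,N-1$.

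\subsection{Characterisation of poles}

\begin{pro}\label{pro:char}
Two oscillators of the same family \eqref{eq:V} have the same configuration if and only if they belong to poles of the same solution.
\end{pro}

Statements of this kind go back to Its and Novokshenov \cite{in}. See \cite{bcg} for case II and \cite[Section~2]{mr18} for case IV with $\theta_0\neq0$. We include an argument that covers all parameters.

\begin{proof}
Suppose that a linear map sends each $\psi_k$ to $c_k$ times the $k$-th subdominant solution of a second oscillator. Then $c_kc_{k+1}$ is its determinant, so $c_{k+2}=c_k$. In case I all $c_k$ are therefore equal, and the configurations agree if and only if the Stokes multipliers do. The proposition is then \cite[Theorem~1]{mas14}, proved in \cite{mas10}.

In the other cases we use the Jimbo--Miwa pairs $Y_\la=\mathcal AY$, $Y_z=\mathcal BY$ \cite{jm}. The matrices are traceless. In case II, with $u'=-\om u$ and $v=\om'-\om^2-\frac12z$,
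\[
\mathcal A=\begin{pmatrix}\la^2+v+\frac12z&u(\la-\om)\\-\frac2u\big(v\la+v\om+\frac12-\alpha\big)&*\end{pmatrix},\qquad
\mathcal B=\begin{pmatrix}\frac12\la&\frac12u\\-\frac vu&*\end{pmatrix}.
\]
In case IV, with $u'=-(\om+2z)u$ and $4v=-\om'+\om^2+2z\om+4\theta_0$,
\[
\mathcal A=\begin{pmatrix}\la+z+\frac{\theta_0-v}\la&u\big(1-\frac\om{2\la}\big)\\ \frac2u\big(v-\theta_0-\theta_\infty+\frac{v(v-2\theta_0)}{\la\om}\big)&*\end{pmatrix},\qquad
\mathcal B=\begin{pmatrix}\la&u\\ \frac2u(v-\theta_0-\theta_\infty)&*\end{pmatrix}.
\]
At a pole $z=a$ the Laurent series shows that $u$ has a simple zero. It also gives $v=(\frac12-\alpha)(z-a)+O((z-a)^2)$ in case II and $v=\theta_0+\theta_\infty+O(z-a)$ in case IV. So $\mathcal A$ and $\mathcal B$ are holomorphic at $z=a$. Eliminating the second component of $Y$ there gives \eqref{eq:V} for the first component, multiplied by $\la^{1/2}$ in case IV.

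The configuration of the system consists of the lines of the subdominant solutions $Y_k$ and, in case IV, the line of solutions $Y_o$ such that $\la^{-\theta_0}Y_o$ is holomorphic. The latter is a line also for $\theta_0=0$, because the residue of $\mathcal A$ is non-zero when $u\om\neq0$. Transport in $z$ multiplies solutions by an entire matrix function of $\la$ of exponential type, so it preserves all these lines. This proves the `if' part.

Conversely, let two solutions have the same configuration. Take a point $z$ at which both are finite and non-zero. The isomorphism between the solution spaces of the two systems is multiplication by a matrix $G(\la)$. It multiplies the normalised $Y_k$ by factors that depend only on the parity of $k$. Hence $G$ is single-valued and tends to a constant diagonal matrix at infinity. In case IV, as $\la\to0$ with bounded argument, $Y_o=O(|\la|^{\Re\theta_0})$ and every solution is $O(|\la|^{-\Re\theta_0}|\log\la|)$. Since $G$ matches the lines of $Y_o$, Cramer's rule gives $G=O(|\log\la|)$, and the singularity at $0$ is removable. So $G$ is constant and diagonal. The entries $\mathcal A_{12}$ of the two systems then have the same zero, which means that the two solutions agree at $z$. As $z$ was generic, they coincide.
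\end{proof}

\subsection{The lattices}

We write $\langle x,y\rangle=\sum_ex_ey_e$ for functions on arcs, one of which has finite support. Let $\mathcal C$ be the space of functions $c$ on the vertices of $P$ with $c(k)+c(k+1)=0$ for all $k$. For $c\in\mathcal C$ put $\hat c_{pq}=c(p)+c(q)$. The constraints \eqref{eq:constraints} say that
\begin{equation}\label{eq:casimir}
\langle t,\hat c\rangle=2\nu c(0)+2\theta_0c(o)\qquad\text{for all }c\in\mathcal C,
\end{equation}
where terms that do not apply are omitted. The right-hand side does not depend on $T$. For $\delta\in\C^T$, extended by zero to the sides, we put, in the notation of \eqref{eq:X},
\[
(B\delta)_e=\delta_{qr}+\delta_{ps}-\delta_{pq}-\delta_{rs}.
\]

\begin{lem}\label{lem:linear}
The matrix $B$ is skew-symmetric, and $c\mapsto\hat c$ is an isomorphism of $\mathcal C$ onto its kernel. If $T$ is admissible, then $\Lambda_T$ is a translate of the rank two lattice of integer vectors parallel to $E_T$.
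\end{lem}

\begin{proof}
A triangle with values $\delta_1,\delta_2,\delta_3$ on its boundary contributes $\sum_j\delta_j(\delta_{j-1}-\delta_{j+1})=0$ to $\langle\delta,B\delta\rangle$, so $B$ is skew-symmetric. On each triangle, the equations $\delta_{pq}=c(p)+c(q)$ determine the three corner values of $c$ uniquely. The condition $(B\delta)_e=0$ says that the two triangles at $e$ assign the same values to its ends. This identifies the kernel and shows that the constraints are independent.

It remains to see that $\Lambda_T\neq\varnothing$. Take any $t'\in\U_T$. In Section \ref{sec:dissections}, which does not use this lemma, we construct an oscillator of the family with cross-ratios $e^{2\pi it'_e}$. Let $W'$ be its Wronskians and $\delta_e=\log(W_e/W'_e)$. Then $t=t'+B\delta/(2\pi i)$ satisfies $e^{2\pi it_e}=X_e$. It satisfies \eqref{eq:casimir} because $\langle B\delta,\hat c\rangle=0$.
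\end{proof}

\section{Nevanlinna functions and dissections of oscillators}\label{sec:dissections}

The ratios of two independent solutions of an oscillator, its Nevanlinna functions, are locally injective and differ by M\"obius transformations. They are the charts of a projective structure on $M$. The potential is $-\frac12$ times the Schwarzian derivative of any chart.

\subsection{Gluing triangles and strips}

Let $T$ be a triangulation and let $t\in\C^T$ satisfy $\Re t_e\geq0$. We build a projective surface $M(T,t)$ from the following pieces.
\begin{itemize}
\item For each triangle of $T$, take an ideal triangle in a round disc, with the Poincar\'e metric of the disc. Each of its three boundary geodesics has a coordinate $\zeta$, real on that geodesic, such that $e^\zeta$ maps the triangle onto the one with vertices $\infty,0,-i$ in the right half-plane. The metric is $|d\zeta|/\cos\Im\zeta$.
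\item For each edge $e$, take the strip $0\leq\Im\zeta\leq2\pi\Re t_e$, with chart $e^\zeta$ and metric $|d\zeta|$. Attach the two adjacent triangles by matching their coordinates with $\zeta$ and with $2\pi it_e-\zeta$.
\item For each side $(k,k+1)$, take the half-plane $\Im\zeta_k\geq0$, with chart $e^{\zeta_k}$ and metric $|d\zeta_k|$. Attach it by matching $\zeta_k$ with the coordinate of the adjacent triangle.
\item If $\sigma_o(t)$ is purely imaginary and non-zero, the triangles at $o$ have no strips between them and spiral towards a closed geodesic of length $2\pi|\sigma_o|$. Attach to it, in the same way, the flat half-cylinder $\{\Im\zeta\geq0\}/2\pi|\sigma_o|\Z$.
\end{itemize}
The horizontal lines of the flat pieces are called \emph{leaves}. The metrics fit together to the \emph{Thurston metric} $\rho|d\la|$. By the formulas above $\log\rho$ is locally of class $C^{1,1}$, and
\begin{equation}\label{eq:curvature}
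\Delta\log\rho=\rho^2\,\mathbf 1_{\mathcal H},
\end{equation}
where $\mathcal H$ is the union of the triangles. The set $\mathcal H$ has finite area. An identification of the projective structure of an oscillator with $M(T,t)$, under which the vertex $k$ lies at infinity in the $k$-th Stokes sector, is called a \emph{dissection} of the oscillator.

\begin{thm}[{\cite[Theorem~1.2]{gm}, \cite[Theorem~1.1]{gg}}]\label{thm:grafting}
The surface $M(T,t)$ is isomorphic to $M$ with the projective structure of an equation $\psi''=V\psi$, its vertices $k$ corresponding in order to the Stokes sectors. Here $V$ is a polynomial of degree $N-2$, plus a polar part of order at most two at $0$ if $P$ is punctured. Conversely, every such equation arises from some $(T,t)$.
\end{thm}

The cited theorems allow apparent singularities and arbitrary exponents. They say that these structures are exactly the graftings of ideal $N$-gons, with a cusp or a geodesic hole at $o$, along measured laminations. Since $P$ carries no non-peripheral closed curve, such a lamination consists of finitely many weighted arcs, which we complete to a triangulation $T$. The grafting weight of $e$ is $2\pi\Re t_e$ and its shear is $-2\pi\Im t_e$.

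\subsection{Behaviour at the singular points}

For a vertex $p$ of $\widetilde M$ we use the chart $w_p=\tilde\psi/\psi_p$, where $\psi_p\tilde\psi'-\psi_p'\tilde\psi=1$. It is defined up to an additive constant.

\begin{lem}\label{lem:ends}
Let $(T,t)$ be a dissection of an oscillator of the form \eqref{eq:V}.
\begin{enumerate}
\item[\rm(i)] As $\la\to\infty$ we have $\rho=2|S'|+O(|\la|^{-3/2})$. On the triangles and strips $\Im S$ stays bounded. On the $k$-th half-plane, $\zeta_k=(-1)^k2S+\gamma_k+o(1)$ for a constant $\gamma_k$.
\item[\rm(ii)] In case IV, as $\la\to0$, we have $\rho=|2\theta_0/\la|\,(1+O(|\la|^\e))$ for some $\e>0$ if $\theta_0\neq0$, and $\rho\sim1/(|\la|\log|\la|^{-1})$ if $\theta_0=0$. If $\Re\theta_0>0$, a path in $\widetilde M$ with $\la\to0$ stays in finitely many pieces if and only if $\Im(\theta_0\log\la)$ is bounded on it. Along such a path $w_o\sim-\la^{-2\theta_0}/(2\theta_0)\to\infty$.
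\item[\rm(iii)] The constraints \eqref{eq:constraints} hold, up to the sign of $\theta_0$ when $\Re\theta_0=0$. With this sign, $W_e\neq0$ and $e^{2\pi it_e}=X_e$ for every edge.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a chart $w$ in which a vertex $p$ lies at $\infty$. Near $p$, each triangle at $p$ is a Euclidean half-strip. Each strip or half-plane at $p$ is a sector, possibly many-sheeted, centred at its other vertex. On finitely many such pieces we therefore have
\begin{equation}\label{eq:rhow}
\rho=|w'/w|\big(1+O(|w|^{-1})\big),\qquad w\to\infty,
\end{equation}
and $\arg w$ is bounded on the triangles and strips. Two boundary coordinates of a triangle are related by $e^{\tilde\zeta}=1/(e^\zeta+i)$, so $\tilde\zeta=-\zeta+o(1)$ at their common vertex.

\emph{The point at infinity.} For $p=k$ we take $w=w_k$. Up to sign and an additive constant it equals both $\psi_{k+1}/\psi_k$ and $\psi_{k-1}/\psi_k$. By \eqref{eq:psik}, $\log w_k=(-1)^k2S+{\rm const}+o(1)$. So $\Im S$ is bounded on the triangles and strips at $k$, they tend to infinity in the direction $2\pi k/N$, and $|w_k|$ grows exponentially on them. The $k$-th half-plane lies between two consecutive such directions, and on it $\zeta_k=\log(\psi_{k+1}/\psi_k)+{\rm const}$. Now (i) follows from \eqref{eq:psik} and \eqref{eq:rhow}.

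Passing through the pieces at $k$ gives $\zeta_{k-1}+\zeta_k=-2\pi i\sigma_k+o(1)$, that is, $\gamma_{k-1}+\gamma_k=-2\pi i\sigma_k$. For even $N$, a full turn increases $S$ by $2\pi i\nu$, so $\gamma_0-\gamma_N=4\pi i\nu$. The alternating sum of the former relations is the first constraint.

\emph{The origin.} Let $w$ be a chart in which $o$ lies at $\infty$. One turn through the pieces at $o$ acts by $w\mapsto e^{2\pi i\sigma_o}w+C$, and it increases $\log w$ by $2\pi i\sigma_o+o(1)$. Unless $\sigma_o$ is an integer, we translate $w$ so that $C=0$. There are three cases.
\begin{itemize}
\item If $\sigma_o\neq0$ and $C=0$, then $w^{-1/\sigma_o}$ is a conformal coordinate vanishing at the puncture.
\item If $\sigma_o$ is a positive integer and $C\neq0$, then $dw$ is single-valued, and the end is the flat neighbourhood of a pole of $dw$ of order $\sigma_o+1$.
\item If $\sigma_o=0$, the end is a hyperbolic cusp, and $w$ is a multiple of the logarithm of a conformal coordinate.
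\end{itemize}
In all cases $w'={\rm const}\cdot\la^{-1-\sigma_o}(1+O(\la))$. The solution $(w')^{-1/2}$ thus has exponent $\frac12+\frac12\sigma_o$. As $\Re\sigma_o\geq0$, this gives the second constraint and shows that we may take $w=w_o$.

If $\Re\theta_0=0$, the metric near $0$ is that of the cylinder or the cusp, which gives (ii). Let $\Re\theta_0>0$. Then $\Im(\theta_0\log\la)$ is bounded near $o$ on each piece. In the first case this is because $\arg w$ is bounded. In the second it is because straight lines of $dw$ enter a multiple pole in definite directions. A deck transformation shifts $\Im(\theta_0\log\la)$ by $2\pi\Re\theta_0$, which gives the converse. On each piece $|\la^{-2\theta_0}|$ is comparable to $|\la|^{-2|\theta_0|^2/\Re\theta_0}$, and $w_o=-\la^{-2\theta_0}(1+O(|\la|^\e))/(2\theta_0)$. With \eqref{eq:rhow}, this proves (ii).

\emph{The cross-ratios.} We have seen that each vertex $p$ lies at $w_p=\infty$. So $X_e$ is the cross-ratio of the positions of $p,q,r,s$ in any chart. In the chart $e^\zeta$ of the strip of $e$ these positions are $\infty$, $ie^{2\pi it_e}$, $0$, $-i$. This completes (iii).
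\end{proof}

If $\Re\theta_0=0\neq\theta_0$, the edges at $o$ have weight zero and may be chosen to spiral in either direction. The two choices give opposite signs of $\sigma_o$. We always choose $\sigma_o=2\theta_0$. With this convention every oscillator \eqref{eq:V} has a dissection with $t\in\U_T$.

Conversely, let $t\in\U_T$. There is exactly one affine change of $\la$ which brings the potential of Theorem \ref{thm:grafting} to the shape \eqref{eq:V} and puts the vertex $0$ in the sector $0$. By Lemma \ref{lem:ends}(iii), the resulting oscillator $V_{T,t}$ has the prescribed $\nu$ and $\theta_0$. We define $A_T(t)$ to be its parameter $a$.

\subsection{Holomorphic dependence}

\begin{lem}\label{lem:holo}
Let $t$ vary near $t^0\in\U_T$ in a complex affine subspace of $E_T$ along which only coordinates with $\Re t^0_e>0$ change. Then $A_T(t)$ is holomorphic in $t$.
\end{lem}

\begin{proof}
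Map $M(T,t^0)$ to $M(T,t)$ as follows. On each changing strip use the real-linear map which fixes $1$ and sends $2\pi it_e^0$ to $2\pi it_e$. On all other pieces use the identity. The Beltrami coefficient is $(t_e^0-t_e)/(t_e+\overline{t_e^0})$ on the strips and zero elsewhere, so it is holomorphic in $t$. By the Ahlfors--Bers theorem \cite{ab}, there are conformal isomorphisms $\la_t\colon M(T,t)\to M$ such that $\la_t(\zeta_0)$ is holomorphic in $(t,\zeta_0)$ on the half-plane $\Im\zeta_0>0$. The potential $V_t$ in the coordinate $\la_t$ is a Laurent polynomial of fixed degree, computed from the chart $e^{\zeta_0}$. Its coefficients are thus holomorphic in $t$.

By Lemma \ref{lem:ends}(i), the dilation which normalises $V_t$ is a constant multiple of $1/g(t)$, where $g(t)=\lim_{y\to+\infty}y^{-2/N}\la_t(iy)$. The translation is then determined by the coefficients. So it suffices to show that $g$ is holomorphic. The function $\la_t(\zeta_0)$ is univalent, and its Schwarzian derivative is $2V_t\,(d\la_t/d\zeta_0)^2-\frac12$. By the Kraus--Nehari inequality, this is bounded by an absolute constant for $\Im\zeta_0\geq1$. Integration gives $|\la_t(iy)|\leq Cy^{2/N}$ for $y\geq1$, locally uniformly in $t$. Vitali's theorem concludes the proof.
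\end{proof}

\section{Comparison of oscillators and the distribution of poles}\label{sec:comparison}

\subsection{Lengths of arcs}

\begin{lem}\label{lem:lengths}
To a dissection one can attach functions $\beta_p$ on $\widetilde M$, one for each vertex, and real numbers $\ell_{pq}$, one for each pair of vertices, with the following properties.
\begin{enumerate}
\item[\rm(i)] Each $\beta_p$ is $1$-Lipschitz for the Thurston metric. We have $\beta_p+\beta_q\leq-2\ell_{pq}$, with equality on every leaf from $p$ to $q$.
\item[\rm(ii)] $\beta_p=\log|w_p|+o(1)$ as $w_p\to\infty$ within finitely many pieces at $p$.
\item[\rm(iii)] $\ell_{pq}=\log|W_{pq}|$ on the edges and sides. For $p,q,r,s$ in cyclic order,
\begin{equation}\label{eq:ptolemy}
e^{\ell_{pr}+\ell_{qs}}=e^{\ell_{pq}+\ell_{rs}}+e^{\ell_{ps}+\ell_{qr}}.
\end{equation}
\item[\rm(iv)] If vectors $\phi_p\in\C^2$ satisfy $\log|\det(\phi_p,\phi_q)|=\ell_{pq}$ on all edges and sides, then $\log|\det(\phi_p,\phi_q)|\leq\ell_{pq}$ for all pairs.
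\end{enumerate}
\end{lem}

\begin{proof}
Collapse each flat piece of $\widetilde M$ along the lines $\Re\zeta={\rm const}$. The triangles then tile an ideal polygon in the hyperbolic plane. We obtain a $1$-Lipschitz map $\kappa\colon\widetilde M\to\mathbb H^2$ which is isometric on triangles and leaves.

On a triangle with vertices $p,q,r$, let $\beta_p$ be the logarithm of the Euclidean distance from $w_p$ to the line through $w_p(q)$ and $w_p(r)$. On a strip or half-plane with vertices $p,q$, let
\[
\beta_p=\log|w_p-w_p(q)|=\log|\psi_q/\psi_p|-\log|W_{pq}|.
\]
These definitions agree on common boundaries and imply (ii). On each piece, $\beta_p$ is the pull-back under $\kappa$ of the logarithm of the height in an upper half-plane model of $\mathbb H^2$ with $p=\infty$. By continuity it is the same height function for all pieces at $p$, and we use it to extend $\beta_p$ to $\widetilde M$.

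The logarithm of a height function is $1$-Lipschitz. The sum of two of them, based at $p$ and $q$, attains its maximum along the geodesic $pq$. We call this maximum $-2\ell_{pq}$, which gives (i). The displayed formula gives $\ell_{pq}=\log|W_{pq}|$ on edges and sides. The numbers $e^{\ell_{pq}}$ are Penner's lambda lengths for the horocycles of height one, and \eqref{eq:ptolemy} is his Ptolemy relation \cite{penner}.

We prove (iv) for a pair $pr$ by induction on the number of edges that it crosses. Let $qs$ be the first such edge, seen from $p$. The pairs $pq$, $ps$, $qr$, $rs$ cross fewer edges than $pr$. The Pl\"ucker relation and \eqref{eq:ptolemy} therefore give $|\det(\phi_p,\phi_r)|\,e^{\ell_{qs}}\leq e^{\ell_{pr}+\ell_{qs}}$.
\end{proof}

In case IV a deck transformation shifts the $\beta_p$ and the $\ell_{pq}$ by constants that depend only on $\nu$ and $\theta_0$. In particular it shifts $\beta_o$ by $\pm4\pi\Im\theta_0$. For two dissections in the same family, the difference $\ell^1-\ell^2$ is thus a function on the arcs of $P$, and it vanishes on the sides.

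\subsection{The comparison inequality}

\begin{thm}\label{thm:comparison}
Let $t^j\in\U_{T_j}$, $j=1,2$, and suppose that $A_{T_1}(t^1)=A_{T_2}(t^2)$. Let $\rho_j$ and $\ell^j$ be the metrics and lengths of the two dissections. Then
\begin{equation}\label{eq:comparison}
4\pi\,\big\langle\Re t^1-\Re t^2,\ \ell^1-\ell^2\big\rangle\ \geq\ \int_M(\rho_1-\rho_2)^2\,d^2\la .
\end{equation}
If the left-hand side is not positive, then the two oscillators coincide and so do the weights. If in addition $T_1=T_2$, then $t^1=t^2$.
\end{thm}

\begin{proof}
Put $f_1=\rho_1(\rho_1-\rho_2)$ and $f_2=\rho_2(\rho_2-\rho_1)$, so that $f_1+f_2=(\rho_1-\rho_2)^2$. We integrate $f_j$ separately over the hyperbolic and the flat pieces of the $j$-th dissection. Since the oscillators have the same $a$, they have the same function $S$.

\emph{Step 1: the hyperbolic pieces.} By Lemma \ref{lem:ends}, the function $u=\log(\rho_1/\rho_2)$ is bounded on $M$. By \eqref{eq:curvature}, $\Delta u=\rho_1^2\mathbf 1_{\mathcal H_1}-\rho_2^2\mathbf 1_{\mathcal H_2}$, which is integrable. On $\C$ and on $\C^*$ there are compactly supported cut-off functions $0\leq\chi_n\leq1$ with $\chi_n\to1$ and $\int|\nabla\chi_n|^2\to0$. The identity
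\[
\int\chi_n^2\,u\Delta u=-\int|\nabla(\chi_nu)|^2+\int u^2|\nabla\chi_n|^2
\]
then gives $\int u\Delta u\leq0$. The inequality $\log x\geq1-1/x$ gives $f_1\leq u\rho_1^2$ and $f_2\leq-u\rho_2^2$. Hence
\begin{equation}\label{eq:step1}
\int_{\mathcal H_1}f_1+\int_{\mathcal H_2}f_2\leq\int_Mu\Delta u\leq0 .
\end{equation}

\emph{Step 2: the leaves.} Let $\Gamma\subset\widetilde M$ be a leaf of the first dissection from $p$ to $q$. Take a segment of $\Gamma$ from $x$ to $y$, with $x$ on the side of $p$. By Lemma \ref{lem:lengths}(i), its $\rho_1$-length is
\[
\beta^1_p(x)-\beta^1_p(y)=\beta_p^1(x)+\beta_q^1(y)+2\ell^1_{pq},
\]
while its $\rho_2$-length is at least
\[
\beta_p^2(x)-\beta_p^2(y)\geq\beta_p^2(x)+\beta_q^2(y)+2\ell^2_{pq}.
\]
Let $x$ run into $p$. By Lemma \ref{lem:ends}, it eventually stays in finitely many pieces at $p$ of the second dissection. Moreover $w_p^1/w_p^2\to1$, by \eqref{eq:psik} if $p=k$ and by Lemma \ref{lem:ends}(ii) if $p=o$. (A strip of positive width can end at $o$ only if $\Re\theta_0>0$.) Thus $\beta^1_p(x)-\beta^2_p(x)\to0$ by Lemma \ref{lem:lengths}(ii). The same holds at $q$, so
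\begin{equation}\label{eq:step2}
\int_\Gamma(\rho_1-\rho_2)\,|d\la|\leq2\big(\ell^1_{pq}-\ell^2_{pq}\big).
\end{equation}
For the leaves of the half-planes the right-hand side is zero.

If there is a cylinder, its closed leaves have $\rho_1$-length $4\pi|\theta_0|$. Their $\rho_2$-length is at least as large, since $\beta_o^2$ changes by this amount along them. So they too give a non-positive integral. The same statements hold with the two dissections exchanged.

\emph{Step 3: truncation.} Let $K_j(R)$ be $M$ with the parts $\Im\zeta_k>R$ of the half-planes of the $j$-th dissection removed. In terms of the local coordinate $\xi=2S(\la)$ near infinity, Lemma \ref{lem:ends}(i) gives
\[
|f_j|\,d^2\la=O\big(|\la|^{-3/2}|S'|^{-1}\big)\,d^2\xi=O\big(|\xi|^{-1-1/N}\big)\,d^2\xi .
\]
Near infinity, $K_j(R)$ is covered by finitely many bands $|\Im\xi|\leq R+C$. Near the origin, $f_1$ and $f_2$ are integrable by Lemma \ref{lem:ends}(ii). So both are integrable on $K_1(R)\cup K_2(R)$. The symmetric difference of $K_1(R)$ and $K_2(R)$ is covered by a bounded number of bands $\big||\Im\xi|-R\big|\leq C$, with $C$ independent of $R$. The integral of $|f_2|$ over it is therefore $O(R^{-1/N})$, and
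\begin{equation}\label{eq:step3}
\int_{K_1(R)}(\rho_1-\rho_2)^2=\int_{K_1(R)}f_1+\int_{K_2(R)}f_2+O\big(R^{-1/N}\big).
\end{equation}

On a flat piece of the first dissection, $f_1\,d^2\la$ is the product of $(\rho_1-\rho_2)|d\la|$ along the leaves and $d\Im\zeta$ across them. The strip of $e$ has width $2\pi\Re t^1_e$. Fubini's theorem and Step 2 thus give
\[
\int_{K_1(R)\setminus\mathcal H_1}f_1\leq4\pi\langle\Re t^1,\ell^1-\ell^2\rangle,
\qquad
\int_{K_2(R)\setminus\mathcal H_2}f_2\leq4\pi\langle\Re t^2,\ell^2-\ell^1\rangle .
\]
We insert these bounds and \eqref{eq:step1} in \eqref{eq:step3} and let $R\to\infty$. This proves \eqref{eq:comparison}.

\emph{Step 4: rigidity.} If the left-hand side of \eqref{eq:comparison} is not positive, then $\rho_1=\rho_2$. Far out in the half-plane $k=0$, the holomorphic function $d\zeta_0^1/d\zeta_0^2$ has modulus one and tends to $1$. So the charts $e^{\zeta_0^1}$ and $e^{\zeta_0^2}$ are proportional, and the potentials agree. The open strips, half-planes and cylinder are the components of the set on which the metric is locally flat. Hence the two dissections have the same strips of positive width, with the same ends and widths, that is, the same weight. Finally, for a given triangulation, $\Im t$ is determined by the oscillator through Lemma \ref{lem:ends}(iii).
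\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:univalent}]
In the interior of the strip or half-plane, every coordinate with $v_e\neq0$ has positive real part. On $E_T$ the coordinate of a folded edge is constant. So both holomorphy statements follow from Lemma \ref{lem:holo}.

Suppose that $A_T(t^1)=A_T(t^2)$ with $t^1-t^2=sv$, and let $\delta$ be the restriction of $\ell^1-\ell^2$ to $T$. Lemmas \ref{lem:ends}(iii) and \ref{lem:lengths}(iii) give
\[
B\delta=-2\pi\Im\big(t^1-t^2\big)=-2\pi(\Im s)\,v .
\]
If $\Im s\neq0$, then $\langle v,\delta\rangle=0$ because $B$ is skew-symmetric. If $\Im s=0$, then $\delta=\hat c$ for some $c\in\mathcal C$, and $\langle v,\delta\rangle=0$ by \eqref{eq:casimir}. In both cases the left-hand side of \eqref{eq:comparison}, which is $4\pi(\Re s)\langle v,\delta\rangle$, vanishes. Hence $t^1=t^2$.
\end{proof}

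\begin{proof}[Proof of Theorem \ref{thm:lattice}]
We first prove the following claim. \emph{If $t^j\in\Pi_{T_j}$ and $A_{T_1}(t^1)=A_{T_2}(t^2)$, then $t^1$ and $t^2$ have the same weight.}

Let $\psi_p$ and $W_{pq}$ belong to the oscillator of some pole of $\om$. Put $\delta^j_e=\ell^j_e-\log|W_e|$ for $e\in T_j$. By the definition of $\Pi_{T_j}$ we have $B\delta^j=0$, so $\delta^j=\hat c^{\,j}$ for a real $c^j\in\mathcal C$. Lemma \ref{lem:lengths}(iv), applied to the vectors $e^{c^j(p)}\psi_p$, gives
\[
\ell^j_{pq}\geq\log|W_{pq}|+\hat c^{\,j}_{pq}
\]
for all arcs, with equality on $T_j$. Therefore $\ell^1-\ell^2\leq\hat c^{\,1}-\hat c^{\,2}$ on $T_1$, and the opposite inequality holds on $T_2$. Since weights are non-negative, \eqref{eq:casimir} yields
\[
\big\langle\Re t^1-\Re t^2,\ \ell^1-\ell^2\big\rangle\leq\big\langle\Re t^1-\Re t^2,\ \hat c^{\,1}-\hat c^{\,2}\big\rangle=0 .
\]
The claim now follows from Theorem \ref{thm:comparison}.

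(i) The oscillator of a pole $a$ has a dissection $(T,t)$. By Lemma \ref{lem:ends}(iii), $T$ is admissible and $t\in\Lambda_T\cap\Pi_T$, and by definition $a=A_T(t)$. Conversely, let $t\in\Lambda_T\cap\Pi_T$. Then $V_{T,t}$ has the cross-ratios $X_e$ of $\om$. These determine the configuration, one triangle after another. By Proposition \ref{pro:char}, $A_T(t)$ is a pole of $\om$.

Labels of the same pole have the same weight, by the claim. Suppose conversely that two labels $(T_1,t^1)$ and $(T_2,t^2)$ have the same weight. Across the edges of weight zero, the triangles of $M(T_1,t^1)$ merge into hyperbolic polygons, which we can cut anew along the remaining edges of $T_2$. We get a dissection $(T_2,t)$ of the same oscillator with $\Re t=\Re t^2$. It has $t\in\Pi_{T_2}$, so $t=t^2$.

(ii) A point of $\Pi_T$ is determined by its weight, so the claim shows that $A_T$ is injective on $\Pi_T$. By Theorem \ref{thm:univalent}, its derivative in every real direction is non-zero on $\U_T^\circ$. It is thus a diffeomorphism on $\Pi_T^\circ$. The weight of a point of $\Pi_T^\circ$ determines $T$, because a folded edge is determined by the loop which surrounds it. By the claim, $D_T$ therefore meets neither $A_{T'}(\Pi_{T'})$ for $T'\neq T$ nor $A_T(\Pi_T\setminus\Pi_T^\circ)$. Together with (i), this proves (ii).
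\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:distortion}]
The map $L$ is injective on real vectors, so it maps the integer vectors onto a lattice. For $v\neq0$, the function
\[
F(s)=\frac{A_T(t+sRv)-A_T(t)}{R\,L(v)}=s+\sum_{n\geq2}a_ns^n
\]
is univalent in the unit disc. By de Branges' theorem \cite{db}, $|a_n|\leq n$. Hence
\[
|RF(1/R)-1|\leq\sum_{n\geq2}nR^{1-n}=\frac{2R-1}{(R-1)^2}.
\]
For a basis $v_1,v_2$ of the integer vectors, the period ratio $\partial_{v_2}A_T/\partial_{v_1}A_T$ is holomorphic and never real on the convex set $\U_T^\circ$. So it takes values in a half-plane. The last assertion is the Schwarz--Pick lemma on the same disc.
\end{proof}

\section{Rational solutions and pole sectors}\label{sec:applications}

We shall repeatedly use that $X_e=-1$ when $\psi_q$ and $\psi_s$ in \eqref{eq:X} are proportional.

\subsection{Proof of Theorem \ref{thm:rational}}

\textbf{Okamoto polynomials.} Put $m'=|m-\frac13|$ and $n'=|n-\frac13|$. Let $\e=\frac13$ if $m,n\geq1$ and $\e=\frac23$ if $m,n\leq0$. The roots of $Q_{m,n}$ are the poles of a rational solution of ${\rm P}_{\rm IV}$ with $2\theta_0=n'$ and $\nu=\frac12-m-\frac12n$. For this solution, $\psi_{k+3}$ is proportional to $\psi_k$ for all $k$ \cite[Theorem~2.3 and Section~3.3]{mr18}.

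Use the chart $\la^{-2\theta_0}(1+O(\la))$ given by the ratio of the Frobenius solutions. In it $o$ lies at $\infty$, and the monodromy is multiplication by $e^{-2\pi in'}=e^{2\pi i\e}$. The monodromy sends the position of the vertex $k$ to that of $k+4$, which is also that of $k+1$. After a rescaling, the vertex $k$ thus lies at $e^{2\pi i\e k}$. The only arcs of $P$ with vanishing Wronskian are the arcs $(k,k+3)$.

If $m,n\leq0$, we shift the names of the vertices by one. In both ranges, \eqref{eq:constraints} is then equivalent to
\[
\sigma_o(t)=n',\qquad \sum_{\text{odd--odd}}t_e-\sum_{\text{even--even}}t_e-\sum_{o\text{--even}}t_e=m',
\]
where the sums run over the edges with the indicated ends. As $m'>0$, an admissible triangulation contains one of the arcs $13$, $35$, $15$, $37$.

A loop $(k,k+4)$ forces the folded edge $ok$. It also cuts off a pentagon, whose only triangulation avoiding the forbidden arcs is $\{(k,k+2),(k+2,k+4)\}$. So $k$ is odd. If there is no loop, the edges not ending at $o$ are $13$, $35$, or both. Hence there are exactly five admissible triangulations. They are the three in the table and the images of the last two under $k\mapsto k+2$. The classes modulo $\Z$ come from \eqref{eq:X}, applied to the positions found above.
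\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l|c}
\text{edges}&\text{constraints}&t\bmod\Z&\#(\Lambda_T\cap\Pi_T)\\ \hline
13,\,35,\,o1,\,o3& t_{13}+t_{35}=m',\ \ t_{o1}+t_{o3}=n'&(\e,\e,\e,\e)&|m|\cdot|n|\\
13,\,o0,\,o1,\,o3& t_{o0}+t_{o1}+t_{o3}=n',\ \ t_{13}=m'+t_{o0}&(\e,-\e,\frac12,\frac12)&\frac12n(n-1)\\
o1,\,15,\,13,\,35& t_{15}+t_{13}+t_{35}=m',\ \ t_{o1}=n'&(-\e,-\e,\frac12,\frac12)&\frac12m(m-1)
\end{array}
\]
The first polygon is a rectangle and the others are triangles. No class is zero, so all lattice points are interior, and Theorem \ref{thm:lattice} applies. As a check, the five counts add up to $m^2+n^2+mn-m-n$, the degree of $Q_{m,n}$.

\textbf{Hermite polynomials.} The roots of $H_{m,n}$ are the poles of a solution with $2\theta_0=n$ and $\nu=-m-\frac12n$. Its monodromy is scalar, and $\psi_0$, $\psi_2$, $\psi_o$ are proportional \cite[Theorem~2.2]{mr18}. The only admissible triangulation is therefore $\{13,35,o1,o3\}$, and all its cross-ratios equal $-1$. The labels are the quadruples of positive half-odd integers with $t_{13}+t_{35}=m$ and $t_{o1}+t_{o3}=n$. This agrees with the count of line complexes in \cite{mr18}.

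\textbf{Yablonskii--Vorob'ev polynomials.} Their roots are the poles of the rational solution of ${\rm P}_{\rm II}$ with $\alpha=n$. For it, consecutive Stokes multipliers have product $-1$ \cite{bcg,bm2}, that is, $\psi_{k+3}$ is proportional to $\psi_k$. Only $\{02,24,40\}$ and $\{13,35,51\}$ avoid the long diagonals of the hexagon, and $\nu>0$ excludes the latter. All cross-ratios equal $-1$. The labels are the triples of positive half-odd integers with sum $n+\frac12$. \qed

\subsection{Proof of Theorem \ref{thm:sector}}

Let $\eta=e^{2\pi ij/5}$. The rotation $V(\la)\mapsto\eta^2V(\eta\la)$ preserves the family $V_{\rm I}$. It replaces $a$ by $\eta^3a$ and $T_j$ by $T_0$. So we may assume $k=0$, and we write $A=A_{T_0}$, where $T_0=\{02,03\}$.

For $t\in\U_{T_0}^\circ$ put $x=e^{\ell_{02}}$ and $y=e^{\ell_{03}}$. All sides have $\ell=0$. Therefore
\[
|e^{2\pi it_{02}}|=y,\qquad|e^{2\pi it_{03}}|=\frac1x,\qquad e^{\ell_{24}}=\frac{1+x}y,\qquad e^{\ell_{13}}=\frac{1+y}x,
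\]
the last two by \eqref{eq:ptolemy}. Let $G\subset\U^\circ_{T_0}$ be the set on which $x^2\leq1+y$ and $y^2\leq1+x$. It is connected, since these inequalities define a convex set of pairs $(x,y)$. On $\Pi_{T_0}$ we have $x=|s_1|$ and $y=|s_{-1}|$. It thus suffices to show that $A(G)$ lies in the sector $|\arg(-z)|<\pi/5$.

The reflection $V^*(\la)=\bar\eta^2\,\overline{V(\eta\bar\la)}$ also preserves the family, and $a^*=\eta^2\bar a$. The mirror image of a dissection of $V$ is a dissection of $V^*$. Its weights and lengths are those of $V$ with the vertices renamed by $p\mapsto j-p$.

Take $j=2$, which fixes the arc $02$ and exchanges $03$ with $24$. For $V=V_{T_0,t}$ with $t\in G$,
\[
\big\langle\Re t-\Re t^*,\ \ell-\ell^*\big\rangle=2\,\Re t_{03}\,(\ell_{03}-\ell_{24})=2\,\Re t_{03}\,\log\frac{y^2}{1+x}\leq0 .
\]
The two weights differ, because $\Re t_{03}>0$. By Theorem \ref{thm:comparison}, $a\neq a^*$. In other words, $A(G)$ does not meet the line $e^{4\pi i/5}\R$. Taking $j=3$, which fixes $03$ and exchanges $02$ with $13$, we see in the same way that $A(G)$ does not meet $e^{-4\pi i/5}\R$. Taking $j=0$, which preserves $G$, we see that $A(G)$ is invariant under complex conjugation. Being connected, $A(G)$ lies in one of the two sectors $|\arg(\pm z)|<\pi/5$.

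To decide which, consider the tritronqu\'ee solution. It has $s_2=s_3=0$ \cite[Theorem~2]{mas14}. So $T_0$ is its only admissible triangulation, with $X_{02}=X_{03}=-1$ and $x=y=1$. Its poles are the infinitely many distinct points $A(\frac12+n_1,\frac12+n_2)$, with $n_1,n_2$ non-negative integers, and they all lie in $A(G)$. Since $\om\sim-\sqrt{z/6}$ for $|\arg z|<4\pi/5$ \cite{boutroux}, only finitely many poles satisfy $|\arg z|<\pi/5$. Hence $A(G)$ lies in the sector $|\arg(-z)|<\pi/5$. \qed

\section{Concluding remarks}

We have shown that the monodromy of a solution of ${\rm P}_{\rm I}$, ${\rm P}_{\rm II}$ or ${\rm P}_{\rm IV}$ enters the position of its poles in only two ways. It selects the admissible triangulations, and it translates a fixed lattice for each of them. The rest is contained in the finitely many functions $A_T$. The single inequality \eqref{eq:comparison} gives their univalence on lines, the disjointness of the pole fields and the sector theorem.

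We have no closed formula for $A_T$. In the WKB approximation the numbers $2\pi it_e$ become periods of $\sqrt V\,d\la$, and the condition $t\in\Lambda_T$ becomes a pair of Bohr--Sommerfeld conditions of the kind studied in \cite{mas10,mr21}. It would be interesting to know whether the condition of Theorem \ref{thm:sector} is necessary, and whether the straight segments joining neighbouring poles of a field can ever cross.

The equations ${\rm P}_{\rm III}$, ${\rm P}_{\rm V}$ and ${\rm P}_{\rm VI}$ are not treated here. The estimates behind Theorem \ref{thm:comparison} are local at the singular points, and the grafting theorem is available for their oscillators. One must, however, deal with infinitely many triangulations and with laminations that are not made of arcs. We expect an analogue of Theorem \ref{thm:lattice} on the universal cover of the domain of the independent variable.

\end{document}
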